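# The singular strata of the obstacle problem are analytic up to codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u\ge0$ solve $\Delta u=f\chi_{\{u>0\}}$ in an open subset of $\mathbb R^n$, with $f>0$ real analytic, for instance $f\equiv1$. We prove that each stratum $\Sigma_m$ of the singular set is the disjoint union of an $m$-dimensional real analytic manifold, which is open in the contact set, and a set of Hausdorff dimension at most $m-1$. Hence the free boundary is an analytic hypersurface outside a closed set of dimension at most $n-2$. If the domain is a ball and the contact set is compact, the whole singular set has dimension at most $n-2$. These bounds are sharp. The main step is a strong unique continuation theorem at singular points of infinite order.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge 2$, let $f>0$ be real analytic in $\Omega$, and let $u\in C^{1,1}_{\rm loc}(\Omega)$ solve
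$$\Delta u=f\chi_{\{u>0\}},\qquad u\ge0 .$$
Write $K=\{u=0\}$ for the contact set. The free boundary consists of regular points, near which it is an analytic hypersurface [C77, KN], and singular points. At a singular point $x$, the functions $r^{-2}u(x+r\,\cdot)$ converge to a nonnegative quadratic form $p_x$ with $\Delta p_x=f(x)$. The singular set $\Sigma$ is the union of the strata
$$\Sigma_m=\{x\in\Sigma:\dim\{p_x=0\}=m\},\qquad 0\le m\le n-1 .$$
The points of $\Sigma_0$ are isolated in $K$. Throughout, $\dim$ denotes Hausdorff dimension.

### Previous results

Caffarelli [C98] showed that $\Sigma_m$ is locally contained in an $m$-dimensional $C^1$ manifold. Colombo, Spolaor and Velichkov [CSV] improved this to $C^{1,\log^\epsilon}$. For $f\equiv1$, Figalli and Serra [FS] proved that $\Sigma_m$ is locally contained in a $C^{1,1}$ manifold outside an "anomalous" set. This set has dimension at most $m-1$, and at most $n-3$ if $m=n-1$. They also covered $\Sigma_m$, up to dimension $m-1$, by countably many $C^2$ manifolds. To my knowledge, the best results to date are the following.

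* **Lower strata, $m\le n-2$.** The best covering results are still those of [CSV, FS]. See [SY] for nonlinear equations.
* **Top stratum.** Franceschini and Savin [FrS] showed that $\Sigma_{n-1}$ has no anomalous points. Building on Figalli, Ros-Oton and Serra [FRS], Franceschini and Zatoń [FZ] proved that, outside a set of dimension at most $n-2$, $\Sigma$ is locally contained in a $C^\infty$ hypersurface.
* **The plane.** For $n=2$, Sakai [Sa1, Sa2] proved by complex analysis that $\Sigma$ is locally an isolated point or an analytic curve.

For $n\ge3$ these are covering theorems. They allow $\Sigma_m$ to be a Cantor set of positive $\mathcal H^m$ measure. This does happen for $f\in C^\infty$: take $u=|x''|^2+\phi(x')$ on $\mathbb R^m\times\mathbb R^{n-m}$, with $\phi\ge0$ smooth and small. Much more is known for *generic* solutions [FRS, Ki], but here we treat every solution.

### New results

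For $1\le m\le n-1$ define
$$\mathcal R_m=\{x\in\Sigma_m:\ \text{near $x$, $K$ is an $m$-dimensional real analytic submanifold}\},\qquad \mathcal X_m=\Sigma_m\setminus\mathcal R_m .$$
Near a point of $\mathcal R_m$ the set $K$ is Lebesgue null, so $\Delta u=f$ and $u$ is analytic. At nearby points of $K$, the Hessian $D^2u$ has rank at least $n-m$ and annihilates the tangent space of $K$. So these points also lie in $\mathcal R_m$. Thus $\mathcal R_m$ is a (possibly empty) analytic manifold, and it is relatively open in $K$.

**Theorem 1.** *For every $1\le m\le n-1$:*

*(a) $\dim\mathcal X_m\le m-1$.*

*(b) $\mathcal R_m$ is relatively closed in $\Sigma_m$, so it is a union of connected components of $\Sigma_m$.*

*(c) If $n\ge3$, every point of $\mathcal X_1$ is isolated in $\Sigma$. Thus $\Sigma_1$ is locally a point or an analytic curve.*

**Corollary 2.** *The free boundary is a real analytic hypersurface outside a relatively closed set of dimension at most $n-2$. If $K$ is compact and $\mathbb R^n\setminus\Omega$ has no bounded component, then*
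$$\dim\Sigma\le n-2 .$$

The last statement applies to the variational problem with which [FS] begins, where $\Omega$ is a ball and the boundary datum lies strictly above the obstacle.

Theorem 1 replaces "is contained in a $C^{1,1}$, $C^2$ or $C^\infty$ manifold" by "is an analytic manifold". The bound on the dimension of the exceptional set is the same as in [FS] for $m\le n-2$, and the same as in [FZ] for $m=n-1$. Anomalous points belong to $\mathcal X_m$, so for $m\le n-2$ we recover the bound of [FS] on their dimension. For $m\ge2$ we do not improve the regularity of the covering manifolds at points of $\mathcal X_m$.

**Sharpness.** Near the origin, $u=\frac{|x''|^2}{2(n-m)}+\operatorname{Re}(x_m+ix_n)^4$ is a solution with $f\equiv 1$, and $K=\mathcal X_m$ is a piece of an $(m-1)$-plane. For Corollary 2, let $Q$ be the harmonic polynomial, even in $x_n$, that equals $(|x|^2-\frac14)^2$ on $\{x_n=0\}$. For small $\epsilon>0$, $\frac12x_n^2+\epsilon Q$ is a solution in $B_1$, and $K=\Sigma$ is an $(n-2)$-sphere.

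### Method

Locally, $u$ is an analytic function plus the Newtonian potential of the positive measure
$$\mu=f\chi_K\,dx .$$
Let $h$ be the minimum of $u$ in the directions normal to the stratum. We show that the $k$-th Taylor coefficient of the spherical mean of $h$ controls a negative moment of $\mu$, up to an error $C^k$. This is a nonlinear relative of Pringsheim's theorem on power series with positive coefficients. The coefficient estimate uses the contour method of Flajolet and Odlyzko [FO]. Applying the resulting inequality at different centres gives unique continuation (Theorem 3).

It remains to bound the set of points of finite order. In the top stratum we use [FZ]. In the lower strata we prove a three-scale inequality in the spirit of Simon [Si]. It uses the zero-capacity observation of [FS] and, as in [SY], comparison with solutions of the unconstrained equation.

## 2. Preliminaries

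### 2.1. Quoted results

**(F1)** [C98]; see [M, FGS] for nonconstant $f$. The set $\Sigma$ is closed in $\Omega$, the map $x\mapsto p_x$ is continuous, and $u(x+y)=p_x(y)+o(|y|^2)$ locally uniformly in $x\in\Sigma$.

**(F2)** [FZ, Theorem 1.1]. Locally there is a closed set $\Sigma^\infty\subset\Sigma$ with $\dim(\Sigma\setminus\Sigma^\infty)\le n-2$ and the following property. For $x\in\Sigma^\infty$ and $k\ge2$ there is a polynomial $P_{k,x}$ of degree at most $k$, depending continuously on $x$, such that
$$u(x+y)=P_{k,x}(y)+O(|y|^{k+1}),\qquad \Delta P_{k,x}(y)=f(x+y)+O(|y|^{k-1}).$$
This is used only in Section 6.

**(F3)** Federer's reduction; see [FS, Lemma 3.5]. Let $S\subset\mathbb R^n$ and $q\ge 0$. Suppose that for each $x\in S$, each sequence $t_i\downarrow0$ has a subsequence along which all accumulation points of the sets $t_i^{-1}(S-x)\cap B_1$ lie in a set of dimension at most $q$. Then $\dim S\le q$.

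### 2.2. Flat points

Assume $0\in\Sigma_m$ and put $d=n-m$. Choose coordinates $x=(x',x'')\in\mathbb R^m\times\mathbb R^d$ in which $p:=p_0$ depends only on $x''$. Then $p\ge c_p|x''|^2$ with $c_p>0$.

Real balls in $\mathbb R^n,\mathbb R^m,\mathbb R^d$ are denoted $B_r,B'_r,B''_r$, and the corresponding complex balls $\mathbb B_r,\mathbb B'_r,\mathbb B''_r$. We write $\nabla''$ for the gradient in $x''$, and $z\cdot z=\sum z_i^2$. A holomorphic map is *real* if it is real at real points. The homogeneous part of degree $j$ of a germ $F$ at $0$ is $F_j$.

Fix $\rho_0\in(0,1)$ such that $|u-p|\le\frac{c_p}{10}|x|^2$ on the cylinder $\{|x'|,|x''|\le\rho_0\}$, and let $\bar f$ be the maximum of $f$ there. Constants are *structural* if they depend only on $n,p,\bar f$. Unless stated otherwise, $c$ and $C$ are structural.

Define the continuous function
$$h(x')=\min_{|x''|\le\rho_0}u(x',x'')\ge0 .$$
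Comparison with $u(x',0)$ shows that every minimizer satisfies $|x''|\le|x'|/2$. In particular, so does every point of $K$ in the cylinder. For $D\subset B'_{\rho_0}$, let $\mu[D]$ be the restriction of $\mu$ to $D\times B''_{\rho_0}$. Writing $|\cdot|$ for total mass, put
$$E(D)=\sup_Dh+|\mu[D]| .$$
We call $0$ a **flat point** if $E(B'_r)=O(r^N)$ as $r\to0$, for every $N$.

**Theorem 3 (strong unique continuation).** *If $0\in\Sigma_m$ is flat, then $0\in\mathcal R_m$.*

### 2.3. Potentials

Let $n\ge3$, and let $\Gamma=c_n|x|^{2-n}$ satisfy $-\Delta\Gamma=\delta_0$. If $\nu$ is a finite measure with density in $[0,\bar f]$, then $V=\Gamma*\nu$ is $C^1$, and
$$\|V\|_\infty\le C|\nu|^{2/n},\qquad\|\nabla V\|_\infty\le C|\nu|^{1/n}.\tag{2.1}$$
For real $y\neq0$, the function $\Gamma(z-y)$ is holomorphic in $|z|\le|y|/4$, and there
$$|D^i\Gamma(z-y)|\le C|y|^{2-n-i},\qquad i=0,1,2.\tag{2.2}$$
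Let $\Gamma_j(z,y)$ be its homogeneous part of degree $j$ in $z$. Put
$$M_j=\int|y'|^{2-n-j}\,d\nu(y),\qquad V_j(z)=\int\Gamma_j(z,y)\,d\nu(y)\quad\text{if }M_j<\infty .$$
Cauchy's estimate gives $|\Gamma_j(z,y)|\le C(4|z|)^j|y|^{2-n-j}$. Hence
$$|V_j(z)|\le C(4|z|)^jM_j.\tag{2.3}$$
If $M_k<\infty$, then for all $t>0$, with $C$ independent of $k$,
$$\Big|V-\sum_{j\le k}V_j\Big|\le Ct^kM_k+C\big(t^{k+n-2}M_k\big)^{2/n}\qquad\text{in }B_{t/8}.\tag{2.4}$$
To see this, split $\nu$ at $|y'|=t$. The terms $j>k$ of the outer part and the terms $j\le k$ of the inner part are each bounded by $C(t/2)^jt^{k-j}M_k$. The inner part has mass at most $t^{k+n-2}M_k$, so (2.1) bounds its potential.

In particular, if all $M_j$ are finite, then $V=\sum_{j\le k}V_j+O(|x|^{k+1})$ for every $k$. This follows from (2.4) with a larger value of $k$.

### 2.4. Critical values

**Lemma 4.** *There is a structural $\epsilon_0>0$ with the following property. Let $O\subset\mathbb C^l$ be open, and let $F$ be holomorphic on $O\times\mathbb B''_r$ with $|F(w,z'')-p(z'')|\le\epsilon r^2$, where $\epsilon\le\epsilon_0$. Then $F(w,\cdot)$ has exactly one critical point $g_F(w)$ in $\mathbb B''_{r/2}$. The map $g_F$ and the critical value $H_F(w)=F(w,g_F(w))$ are holomorphic, and*
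$$|g_F|\le C\epsilon r,\qquad|H_F|\le\epsilon r^2 .$$
*If $F(w,\cdot)$ is real, it is uniformly convex on $B''_{r/2}$ with minimum point $g_F(w)$. If $F+W$ satisfies the same hypothesis as $F$, then*
$$|H_{F+W}-H_F|\le\sup|W|,\qquad|H_{F+W}-H_F-W(\cdot,g_F)|\le Cr^{-2}\sup|W|^2.\tag{2.5}$$

*Proof.* By Cauchy's estimates, the first and second $z''$-derivatives of $F-p$ are bounded on $\mathbb B''_{r/2}$ by $C\epsilon r$ and $C\epsilon$. This gives the convexity. It also shows that $z''\mapsto z''-(D^2_{z''}p)^{-1}\nabla''F$ is a contraction of $\mathbb B''_{r/2}$ into $\mathbb B''_{C\epsilon r}$. The contraction is holomorphic in $w$, and it preserves real points when $F(w,\cdot)$ is real. Its fixed point is $g_F$.

For $0\le s\le1$ we have
$$\tfrac{d}{ds}H_{F+sW}=W(\cdot,g_{F+sW}),\qquad |g_{F+sW}-g_F|\le Cr^{-1}\sup|W|.$$
Integrating in $s$ gives (2.5). Comparing $F$ with $p$ gives the bound on $H_F$. ∎

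We also use the lemma after a translation, or after adding to $F$ a function of $w$, which is then added to $H_F$. By uniqueness, the critical points obtained on nested concentric domains agree.

If $|F-p|\le\epsilon|z|^2$ on $\mathbb B_{2r}$, with $\epsilon$ small, we may apply the lemma on $\mathbb B'_s\times\mathbb B''_s$ for all $s\le r$. This gives
$$|g_F(z')|\le C\epsilon|z'|,\qquad|H_F(z')|\le C\epsilon|z'|^2\qquad\text{on }\mathbb B'_r.\tag{2.6}$$
Finally, if $F$ is real analytic near $0$ and $k\ge2$, then
$$u=F+O(|x|^{k+1})\quad\Longrightarrow\quad h=H_F+O(|x'|^{k+1}),\tag{2.7}$$
because both minima are attained at points with $|x''|\le|x'|$.

## 3. A moment inequality

In this section $2\le m\le n-1$. We write $d\theta$ for the uniform probability measure on the real sphere $S^{m-1}$, and $[\zeta^k]$ for the $k$-th Taylor coefficient at $\zeta=0$. Given a real holomorphic germ $g:(\mathbb C^m,0)\to(\mathbb C^d,0)$ and a real $y\ne0$, set
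$$Z_k(y)=[\zeta^k]\int\Gamma\big((\zeta\theta,g(\zeta\theta))-y\big)\,d\theta .$$

**Lemma 5 (positivity).** *There are dimensional constants $\epsilon_1,c>0$ with the following property. Let $y=(y',g(y'))$ with $y'\in\mathbb R^m\setminus\{0\}$. Suppose that $g$ is holomorphic on $\mathbb B'_{4|y'|}$ and $|Dg|\le\epsilon_1$ there. Then*
$$Z_k(y)\ge\frac ck\,|y'|^{2-n-k}\qquad\text{for all even }k\ge2 .$$

*Proof.* By scaling, assume that $y'=e$ is a unit vector. Put $q=(n-2)/2$ and
$$Q=(\zeta\theta-e)\cdot(\zeta\theta-e),\qquad G=(g(\zeta\theta)-g(e))\cdot(g(\zeta\theta)-g(e)).$$
Then $Z_k(y)=c_n[\zeta^k](\Phi+\Psi)$, where
$$\Phi(\zeta)=\int Q^{-q}\,d\theta,\qquad\Psi(\zeta)=\int Q^{-q}\big[(1+G/Q)^{-q}-1\big]\,d\theta .$$
Both germs are even in $\zeta$.

*The main term.* In $\mathbb R^m$ we have $\Delta^j|x'|^{-2q}=4^j(q)_j(d/2)_j|x'|^{-2q-2j}$, where $(\cdot)_j$ is the rising factorial. Pizzetti's formula for spherical means and Stirling's formula give
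$$[\zeta^{2j}]\Phi=\frac{(q)_j\,(d/2)_j}{(m/2)_j\,j!}\ge c\,j^{d-2}.$$
Since $d\ge1$, it suffices to prove $|[\zeta^k]\Psi|\le C\epsilon_1^2k^{d-2}$.

*Continuation of $\Psi$.* Write $\theta=e\cos\varphi+\omega\sin\varphi$, with $\omega\in S^{m-2}\subset e^\perp$ and $\varphi\in[0,\pi]$. Then $d\theta$ is a constant multiple of $\sin^{m-2}\varphi\,d\varphi\,d\omega$. For small $\zeta$, Cauchy's theorem lets us move the path of integration to $\varphi=s-i\sin s$, $0\le s\le\pi$. On this path
$$Q=(\zeta-w)(\zeta-w^{-1}),\qquad w=e^{is+\sin s}.$$
Define
$$D^+=\{re^{i\alpha}:0\le\alpha\le\pi,\ 0\le r\le e^{\frac12\sin\alpha}\}\setminus\{\pm1\},\qquad \varrho=\min\{|\zeta-1|+s,\ |\zeta+1|+\pi-s\}.$$

We claim that $|\zeta-w^{\pm1}|\ge c\varrho$ for $(\zeta,s)\in\overline{D^+}\times[0,\pi]$. For $0<s<\pi$, neither $w$ nor $w^{-1}$ lies in $\overline{D^+}$. By compactness and symmetry, it is therefore enough to check the claim near $(\zeta,s)=(1,0)$. There $\log\zeta$ lies in the closed sector $\{\operatorname{Im}\ge0,\ \operatorname{Re}\le\frac12\operatorname{Im}\}$, while $\log w^{\pm1}=\pm(1+i)s+O(s^3)$. The line $\mathbb R(1+i)$ meets this sector only at $0$, and the claim follows.

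For $\zeta\in D^+$ we have $|\zeta\theta|^2\le \exp(1)\cosh2<16$. Also $|\zeta\theta-e|\le C\varrho$, because $\zeta\theta-e$ vanishes at $(\zeta,s)=(1,0)$ and $(-1,\pi)$. Hence
$$|Q|\ge c\varrho^2,\quad|\partial_\zeta Q|\le C\varrho,\quad|G|\le C\epsilon_1^2\varrho^2,\quad|\partial_\zeta G|\le C\epsilon_1^2\varrho,\quad|\sin\varphi|\le C\varrho .$$
Take $\epsilon_1$ so small that $|G/Q|\le\frac12$. The set $D^+$ is star-shaped, so $Q^{-q}$ can be continued along rays from $\zeta=0$. The deformed integral thus continues $\Psi$ to a neighbourhood of $D^+$. By evenness, $\Psi$ extends to $D^+\cup(-D^+)$; the two definitions agree on $(-1,1)$ by the identity theorem. The bounds above give, on $D^+$,
$$|\Psi'(\zeta)|\le C\epsilon_1^2\int_0^\pi\varrho^{1-n}\varrho^{m-2}\,ds\le C\epsilon_1^2\operatorname{dist}(\zeta,\{\pm1\})^{-d},$$
and the resulting bound also holds on $-D^+$.

*The coefficient.* Apply Cauchy's formula on the contour $\zeta=\exp(i\alpha+\frac12|\sin\alpha|-\frac1k)$, $0\le\alpha\le2\pi$. Its distance from $\pm1$ is at least $c/k$. Therefore
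$$k\,|[\zeta^k]\Psi|\le C\epsilon_1^2k^d\int_0^{2\pi}e^{-k|\sin\alpha|/2}\,d\alpha\le C\epsilon_1^2k^{d-1}.\qquad∎$$

The next proposition improves smallness $e^{-\eta k}$ to smallness $e^{-k}$, on a ball whose radius does not depend on $\eta$.

**Proposition 6.** *There is a structural $\sigma\in(0,\frac18)$ such that for each $\eta\in(0,1)$ there are $\epsilon>0$ and $k_0$ with the following property.*

*Let $k\ge k_0$ be even and put $\beta=e^{-\eta k}$. Let $A$ be real holomorphic on $\mathbb B_1$ with $|D^2A-D^2p|\le\epsilon$. Let $\nu$ be a measure on $\{|y'|\le4\}$ with density in $[0,\bar f]$ and $M_k<\infty$. Put*
$$v=A+\Gamma*\nu,\qquad F=A+\sum_{j\le k}V_j ,$$
*and assume:*

*(i) $\nabla''v(0)=0$ and $M_2\le\beta$;*

*(ii) $|y''|\le|y'|$ and $|\nabla''A(y)-\nabla''A(0)|\le\beta|y'|$ for $\nu$-a.e. $y$ with $|y'|\le\frac1{16}$;*

*(iii) $|(H_F)_j|\le e^{-k}$ on $S^{m-1}$ for $0\le j\le k$.*

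*Then $\nu(\{|y'|\le2\sigma\})\le e^{-k}$, and for every $x'\in B'_{2\sigma}$ there is $x''\in B''_{2\sigma}$ with $|v(x',x'')|\le Ce^{-k}$.*

*Proof.* Throughout, $\epsilon$ is small and $k_0$ is large depending on $\eta$. The constants $c,C$ do not depend on $\eta$ or $k$, and $C_\eta$ does not depend on $k$.

Put $\tilde A=A-A(0)-\nabla A(0)\cdot z$ and $W=\sum_{j=2}^kV_j$. By (i), $F-\tilde A-W$ is an affine function of $z'$ alone. By (2.3), $|\tilde A+W-p|\le C(\epsilon+\beta)|z|^2$ near $0$. So the germ $H_F$ is well defined, and it differs from $H_{\tilde A+W}$ by an affine function.

Let $g=g_{\tilde A}$. By (2.6), $|g(z')|\le C\epsilon|z'|$ and $|H_{\tilde A}|\le C$ on $\mathbb B'_{1/2}$, and $|Dg|\le C\epsilon$ on $\mathbb B'_{1/4}$. By (ii) and uniform convexity,
$$|y''-g(y')|\le C\beta|y'|\qquad\text{for $\nu$-a.e. $y$ with }|y'|\le\tfrac1{16}.\tag{3.1}$$
Also $|\nu|+M_1\le CM_2\le C$. Since $s^{j-2}\le1+s^{k-2}$ for $s>0$ and $2\le j\le k$,
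$$r^{j-2}M_j\le M_2+r^{k-2}M_k\qquad(2\le j\le k,\ r>0).\tag{3.2}$$

**Step 1: a sharper kernel bound.** Let $\kappa=\eta/4$. For $\theta\in S^{m-1}\subset\mathbb R^n$ and real $y$, the expression $(\zeta\theta-y)\cdot(\zeta\theta-y)$ is a monic quadratic in $\zeta$ whose roots have modulus $|y|$. Its modulus is therefore at least $(1-e^{-\kappa})^2|y|^2$ when $|\zeta|\le e^{-\kappa}|y|$. Put
$$P(\theta,r)=\{(\zeta\theta,z''):|\zeta|\le r,\ |z''|\le\tau r\},$$
with $\tau=\tau(\eta)\in(0,1)$ small. Then $\Gamma(\cdot-y)$ is holomorphic on $P(\theta,e^{-\kappa}|y|)$, and there
$$|\Gamma(z-y)|+|y|\,|\nabla\Gamma(z-y)|\le C_\eta|y|^{2-n}.\tag{3.3}$$
Cauchy's estimate on complex lines through $0$ gives
$$|V_j|\le C_\eta e^{\kappa j}r^jM_j\qquad\text{on }P(\theta,r),\text{ for all }r>0.\tag{3.4}$$
We take $\epsilon$ so small that $|g(z')|\le\tau|z'|$ and $4\epsilon\le\epsilon_0\tau^2$.

In Steps 2 and 3 we prove that
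$$M_k\le C_*^k\qquad\text{for a structural }C_*\ge4.\tag{3.5}$$
For this we may assume $M_k\ge4^k$.

**Step 2: the nonlinear terms.** Define $r\in(0,\frac14)$ by $r^{k-2}M_k=\beta$. By (3.2) and (3.4),
$$|W|\le C_\eta e^{\kappa k}\beta r^2=C_\eta e^{-3\eta k/4}r^2\qquad\text{on }P(\theta,r).$$
So Lemma 4 applies to $\tilde A$ and $\tilde A+W$, with parameter $\zeta$, $|\zeta|<r$, and fibre $\mathbb B''_{\tau r}$. By (2.5), the function
$$\zeta\mapsto H_{\tilde A+W}(\zeta\theta)-H_{\tilde A}(\zeta\theta)-W(\zeta\theta,g(\zeta\theta))$$
is bounded by $C_\eta e^{2\kappa k}\beta^2r^2$ for $|\zeta|<r$. Its $k$-th coefficient therefore has modulus at most
$$C_\eta e^{2\kappa k}\beta^2r^{2-k}=C_\eta e^{-\eta k/2}M_k.\tag{3.6}$$
The $k$-th coefficient of $H_{\tilde A}(\zeta\theta)$ has modulus at most $C2^k$.

**Step 3: the linear term.** Since $g(0)=0$, only $\Gamma_1,\dots,\Gamma_k$ contribute to $Z_k$. By (2.3), the $k$-th coefficient of $V_1(\zeta\theta,g(\zeta\theta))$ has modulus at most $C2^k$. Hence
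$$[\zeta^k]\int W(\zeta\theta,g(\zeta\theta))\,d\theta\ge\int Z_k\,d\nu-C2^k .$$

For $|y'|>\frac1{16}$, (2.2) and Cauchy's estimate on $|\zeta|=\frac1{128}$ give $|Z_k(y)|\le C^k$. These points also contribute at most $C^k$ to $M_k$.

For $0<|y'|\le\frac1{16}$ and any $y''$, (3.3) and Cauchy's estimate on $|\zeta|=e^{-\kappa}|y'|$ give $|\nabla Z_k(y)|\le C_\eta e^{\kappa k}|y'|^{1-n-k}$. By Lemma 5 and (3.1), for $\nu$-a.e. such $y$,
$$Z_k(y)\ge\Big(\frac ck-C_\eta e^{\kappa k}\beta\Big)|y'|^{2-n-k}\ge\frac c{2k}|y'|^{2-n-k}.$$

Combining these bounds with (iii) and (3.6), we get
$$1\ge\int(H_F)_k\,d\theta\ge\Big(\frac c{2k}-C_\eta e^{-\eta k/2}\Big)M_k-C^k .$$
For $k\ge k_0$ the bracket is at least $c/(4k)$. This proves (3.5).

**Step 4: conclusion.** Put $t=(C_*e^n)^{-2}$ and $\sigma=t/96$. For $k\ge4$ we have $t^{k-2}M_k\le e^{-nk}$. In particular
$$\nu(\{|y'|\le t\})\le t^{k+n-2}M_k\le e^{-k}.$$

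By (3.2) and (2.3), $|W|\le C\beta|z|^2$ on $\mathbb B_{t/8}$. By (2.6), $g_F$ and $H_F$ are holomorphic on $\mathbb B'_{t/16}$, with $|g_F(z')|\le|z'|$, and $|(H_F)_j|\le C(16/t)^j$ on $S^{m-1}$ for $j\ge2$.

Let $x'\in B'_{2\sigma}$ and $x=(x',g_F(x'))$. Then $x$ is a real point of $B_{t/8}$. Using (iii) for $j\le k$,
$$|F(x)|=|H_F(x')|\le e^{-k}\sum_{j\le k}(2\sigma)^j+C\sum_{j>k}3^{-j}\le Ce^{-k}.$$
Finally, $|v(x)-F(x)|\le Ce^{-k}$ by (2.4). ∎

## 4. Proof of Theorem 3

It suffices to show that $E(B'_R)=0$ for some $R>0$. Indeed, then $u$ is analytic near $0$ and $H_u=h=0$. So near $0$ the set $K$ is the graph of the analytic map $g_u$.

Adding a variable on which $u$ does not depend preserves both flatness and this conclusion. We may therefore assume $m\ge2$, and hence $n\ge 3$.

Suppose, for a contradiction, that $E(B'_R)>0$ for all $R>0$. Then
$$\psi(R)=-\log E(B'_R)$$
is finite, continuous and nonincreasing. By flatness, $\psi(R)/\log(1/R)\to\infty$ as $R\to0$, and all moments $M_j$ of $\mu[B'_{\rho_0}]$ are finite.

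The function $U_\rho=u-\Gamma*\mu[B'_\rho]$ solves $\Delta U_\rho=f$ near $0$, so it is analytic there. By Section 2.3,
$$|D^2U_\rho(0)-D^2p|\le C\int|y'|^{-n}\,d\mu[B'_\rho]\to0\qquad\text{as }\rho\to0 .$$
Thus, given $\delta>0$, for every sufficiently small $\rho$ there is $\rho_1\in(0,\rho)$ such that
$$\int|y'|^{-n}\,d\mu[B'_\rho]\le\delta,\qquad U_\rho\text{ is holomorphic and }|D^2U_\rho-D^2p|\le\delta\text{ on }\mathbb B_{\rho_1}.\tag{4.1}$$
Put $c_1=\sigma/2$.

### Step 1: balls centred at the origin

We show that
$$\psi(c_1R)/\psi(R)\to\infty\qquad\text{as }R\to0.\tag{4.2}$$

Fix $\eta\in(0,1)$ and take $\epsilon$ from Proposition 6. Let $\delta$ be a small structural multiple of $\epsilon$, and fix $\rho,\rho_1$ as in (4.1). For small $\ell>0$ define
$$A(z)=\ell^{-2}\big(U_\rho+\Gamma*\mu[B'_\rho\setminus B'_{4\ell}]\big)(\ell z),\qquad\nu(S)=\ell^{-n}\mu[B'_{4\ell}](\ell S).$$
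Then $v=\ell^{-2}u(\ell\,\cdot)$. By (4.1) and (2.2), $|D^2A-D^2p|\le\epsilon$ on $\mathbb B_1$.

Let $\omega=\ell^{-n}e^{-\psi(4\ell)}$. By flatness, for small $\ell$ and all $0<s\le4$,
$$\nu(\{|y'|<s\})\le\min\{\omega,s^{4n}\}\le\omega^{1/2}s^{2n}.$$
Hence $M_2\le C\omega^{1/2}$.

Let $y\in\operatorname{supp}\nu$ with $|y'|\le\frac1{16}$. Then $|y''|\le|y'|$ and $\nabla v(y)=\nabla v(0)=0$. Split $\nu$ into its parts on $\{\xi:|\xi'|<4|y|\}$ and on the complement, and use (2.1) and (2.2) respectively. This gives
$$|\nabla A(y)-\nabla A(0)|=|\nabla V(y)-\nabla V(0)|\le C\big(\omega^{1/2}|y|^{2n}\big)^{1/n}+C|y|M_2\le C\omega^{1/(2n)}|y'| .$$

Let $k$ be the largest even integer not exceeding $\psi(4\ell)/(3n\eta)$. For small $\ell$ we have $k\ge k_0$ and $C\omega^{1/(2n)}\le e^{-\eta k}$. So (i) and (ii) hold. Since $v=F+O(|x|^{k+1})$, flatness and (2.7) give $(H_F)_j=0$ for $j\le k$. So (iii) holds.

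Proposition 6 now yields $E(B'_{2\sigma\ell})\le C\ell^2e^{-k}\le e^{-k}$. Thus the lower limit in (4.2) is at least $1/(3n\eta)$. As $\eta$ is arbitrary, (4.2) follows.

### Step 2: selection of radii

Let $\Lambda\ge2n$ be a structural integer, to be fixed in (4.7). Put $\gamma=c_1^2$, fix an integer $J>1/\gamma$, and set
$$\eta=\Lambda^{-J}/(8n).$$
Take $\epsilon$ from Proposition 6 for this $\eta$, and let $\delta$ be a small structural multiple of $\epsilon$.

For large $j$, let $R_j$ be the largest radius with $\psi(R_j)=\Lambda^j$. Then $R_j\downarrow0$, and $\psi(R)\ge\Lambda^j$ if and only if $R\le R_j$. By (4.2), for each fixed $q\in\mathbb N$,
$$R_{j+q}\ge c_1R_j\qquad\text{for all large }j.\tag{4.3}$$
In particular $R_j^{1/j}\to1$. Fix $i_0$ so large that (4.1) holds with $\rho=R_{i_0}$ and some $\rho_1$, that $R_i>2\gamma^i$ for $i\ge i_0$, and that
$$\sum_{i>i_0}\gamma^{-ni}e^{-\Lambda^{i-1}}\le\delta .$$

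Call $j>i_0$ *good* if $R_i-R_j\ge\gamma^i$ for all $i_0\le i<j$. There are infinitely many good $j$. Indeed, the positive sequence $R_j-2\gamma^j$ tends to $0$, so infinitely many of its terms are smaller than all previous ones. For such $j$ we have $R_i-R_j\ge2\gamma^i-2\gamma^j\ge\gamma^i$.

**Claim.** If $j$ is good and sufficiently large, then
$$R_j-R_{j+1}\ge\gamma\,(R_{j-J}-R_j).\tag{4.4}$$

Assume the Claim. The right side of (4.4) is at least $\gamma^{j-J+1}\ge\gamma^j$, so $j+1$ is also good. Hence (4.4) holds for all $j$ from some $j_0$ on. Summing over $j\ge j_0$ gives
$$R_{j_0}\ge\gamma\,(R_{j_0-J}+\dots+R_{j_0-1})\ge\gamma J\,R_{j_0}.$$
This contradicts $\gamma J>1$. It remains to prove the Claim.

### Step 3: proof of the Claim

Put
$$\ell=c_1(R_{j-J}-R_j),\qquad k=2\Lambda^j,\qquad\beta=e^{-\eta k}.$$
By goodness and (4.3), $c_1\gamma^j\le\ell\le R_{j+1}$. In particular $\ell^{-1}=e^{o(k)}$ as $j\to\infty$.

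Fix $a\in\mathbb R^m$ with $|a|\le R_{j+1}-\sigma\ell$. The estimates below hold for large good $j$, uniformly in $a$. We have
$$B'_{\sigma\ell}(a)\subset B'_{R_{j+1}},\qquad B'_{4\ell}(a)\subset B'_{R_{j-J}} ,$$
and
$$E(B'_{R_{j+1}})=e^{-\Lambda k/2},\qquad E(B'_{R_{j-J}})=\beta^{4n}\le\ell^n\beta^{2n}.\tag{4.5}$$

*Decomposition.* Split $\mu[B'_\rho]=\mu^{\rm in}+\mu^{\rm mid}+\mu^{\rm far}$ according to whether $|y'-a|$ lies in $[0,\sigma\ell)$, $[\sigma\ell,4\ell)$ or $[4\ell,\infty)$. For $i_0<i\le j-J$, the shell $\{R_i\le|y'|<R_{i-1}\}$ has mass at most $e^{-\Lambda^{i-1}}$. By goodness, $|y'-a|\ge\gamma^i$ on this shell. Hence
$$\int|y'-a|^{-n}\,d(\mu^{\rm mid}+\mu^{\rm far})\le(\sigma\ell)^{-n}\beta^{4n}+\sum_{i>i_0}\gamma^{-ni}e^{-\Lambda^{i-1}}\le2\delta .$$
Put
$$U^{\rm far}=U_\rho+\Gamma*\mu^{\rm far},\qquad U=U^{\rm far}+\Gamma*\mu^{\rm mid}=u-\Gamma*\mu^{\rm in}.$$
By (4.1) and (2.2), for every real $b$ with $|b|\le\rho_1/2$, the function $U^{\rm far}$ is holomorphic on $\mathbb B_\ell((a,b))$, and $U$ is holomorphic on $\mathbb B_{\sigma\ell/4}((a,b))$. On these balls their Hessians are within $C\delta\le\epsilon$ of $D^2p$.

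In particular, $U(x',\cdot)$ is uniformly convex on $\{|x''|\le\rho_1/2\}$ when $|x'-a|<\sigma\ell/4$. By (2.1) and (4.5), for these $x'$,
$$\|U-u\|_\infty\le Ce^{-\Lambda k/n},\qquad\Big|\min_{|x''|\le\rho_1/2}U(x',x'')\Big|\le Ce^{-\Lambda k/n}.\tag{4.6}$$

From now on, let $b$ be the minimum point of $U(a,\cdot)$. By uniform convexity and (4.6), $b$ is within $Ce^{-\Lambda k/(2n)}$ of a minimum point of $u(a,\cdot)$. The latter has modulus at most $|a|$. So $b\to0$ as $j\to\infty$, and $\nabla''U(a,b)=0$.

Put $x_0=(a,b)$ and
$$A=\ell^{-2}U^{\rm far}(x_0+\ell\,\cdot),\qquad\nu(S)=\ell^{-n}\mu^{\rm mid}(x_0+\ell S),\qquad v=\ell^{-2}U(x_0+\ell\,\cdot).$$
Then $v=A+\Gamma*\nu$, and $\nu$ is carried by $\{\sigma\le|y'|\le4\}$. We check the hypotheses of Proposition 6.

*Hypothesis (i).* We have $\nabla''v(0)=0$. By (4.5), $M_2\le\sigma^{-n}\beta^{2n}\le\beta$.

*Hypothesis (ii).* Let $y\in\operatorname{supp}\nu$ with $|y'|\le\frac1{16}$. Then $x_0+\ell y\in K$, so $\nabla u$ vanishes there. By (2.1), (4.5) and $\nabla''v(0)=0$,
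$$|\nabla''A(y)|+|\nabla''A(0)|\le C\beta^2\le\sigma\beta\le\beta|y'| .$$
The Hessian bound for $U^{\rm far}$ holds along the segment from $x_0$ to $x_0+\ell y$. Hence $|\nabla p(y'')|\le\epsilon|y|+\beta|y'|$. As $\epsilon$ and $\beta$ are small, this forces $|y''|\le|y'|$.

*Hypothesis (iii).* By (2.6), $H_v$ is holomorphic on $\mathbb B'_{\sigma/8}$ and differs there from an affine function by at most $C$. By convexity and (4.6),
$$|H_v|\le C\ell^{-2}e^{-\Lambda k/n}\le e^{-\Lambda k/(2n)}\qquad\text{on the real ball }B'_{\sigma/8}.$$
So the affine function is bounded too, and $|H_v|\le C$ on $\mathbb B'_{\sigma/8}$.

For $\theta\in S^{m-1}$, apply the two-constants theorem to $\zeta\mapsto H_v(\zeta\theta)$ in the upper and lower half-discs of radius $\sigma/8$. It gives an absolute constant $\alpha>0$ such that
$$|H_v(\zeta\theta)|\le Ce^{-\alpha\Lambda k/(2n)}\qquad\text{for }|\zeta|\le\sigma/16 .$$
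We fix $\Lambda$ so that
$$\frac{\alpha\Lambda}{2n}\ge2+\log\frac{16}\sigma.\tag{4.7}$$
This choice involves only $n$ and $\sigma$. Cauchy's estimate now gives $|(H_v)_i|\le e^{-k}$ on $S^{m-1}$ for $i\le k$. Since $v-F=O(|z|^{k+1})$, (2.5) shows that $H_v$ and $H_F$ have the same $k$-jet. This proves (iii).

*Conclusion.* Proposition 6, (4.5) and (4.6) give
$$E(B'_{2\sigma\ell}(a))\le Ce^{-k}.$$
At most $C\ell^{-m}$ such balls, with admissible centres $a$, suffice to cover $B'_{R_{j+1}+\sigma\ell/2}$. Since $E$ is subadditive,
$$\psi(R_{j+1}+\sigma\ell/2)\ge k-o(k)\ge\Lambda^j .$$
Therefore $R_j-R_{j+1}\ge\sigma\ell/2=\gamma(R_{j-J}-R_j)$. This proves the Claim and Theorem 3. ∎

## 5. Proof of Theorem 1 for $m\le n-2$

Let $0\in\Sigma_m$ with $d=n-m\ge2$. We keep the coordinates and the form $p=p_0$ fixed. In this section, $o(\cdot)$ refers to the limit $(x,r)\to(0,0)$ with $x\in\Sigma$.

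### 5.1. An excess function

Put
$$A_{x,r}=u-\Gamma*(\mu|_{B_{8r}(x)}),\qquad\mathcal M(x,r)=r^{2-n}\mu(B_{8r}(x)).$$
By (F1), $u-p(\cdot-x)=o(r^2)$ on $B_{8r}(x)$. So
$$K\cap B_{8r}(x)\subset\{|y''-x''|\le o(r)\}.$$
It follows that $\mathcal M(x,r)=o(r^2)$. By (2.1), $A_{x,r}-p(\cdot-x)=o(r^2)$ on $B_{8r}(x)$.

The last bound extends to the complex ball $\mathbb B_{2r}(x)$. To see this, fix an analytic $\phi$ near $0$ with $\Delta\phi=f$, and put
$$\phi^x(z)=\phi(z)-\phi(x)-\nabla\phi(x)\cdot(z-x)-\phi_2(z-x).$$
Then $\phi^x=o(r^2)$ on $\mathbb B_{8r}(x)$. The function $A_{x,r}-p(\cdot-x)-\phi^x$ is harmonic in $B_{8r}(x)$. Poisson's formula extends it holomorphically to $\mathbb B_{2r}(x)$, with bound $o(r^2)$.

Lemma 4 therefore defines the critical value $H_{x,r}$ of $A_{x,r}$ on $\mathbb B'_r(x')$. Set
$$N(x,r)=\sup_{\mathbb B'_r(x')}|H_{x,r}|+\mathcal M(x,r)=o(r^2).$$

*Change of centre and scale.* Fix $t_0>0$. Let $t\in[t_0,\frac14]$ and $y\in\Sigma$ with $|y-x|\le r/4$. Then $A_{y,tr}-A_{x,r}$ is the potential of $\mu$ restricted to $B_{8r}(x)\setminus B_{8tr}(y)$. By (2.2), it is bounded by $C(t_0)\mathcal M(x,r)=o(r^2)$ on $\mathbb B_{2tr}(y)$. So, for $(x,r)$ small depending on $t_0$, Lemma 4 applies to both functions on $\mathbb B'_{tr}(y')\times\mathbb B''_{tr}(y'')$. By uniqueness of the critical point, the critical value of $A_{x,r}$ obtained there is $H_{x,r}$. Thus (2.5) gives
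$$\Big|N(y,tr)-\sup_{\mathbb B'_{tr}(y')}|H_{x,r}|\Big|\le C(t_0)\mathcal M(x,r),\qquad\text{and so}\quad N(y,tr)\le C(t_0)N(x,r).\tag{5.1}$$

*The mass is of lower order.* We claim that
$$\mathcal M(x,r/16)\le o(1)\,N(x,r).\tag{5.2}$$
Let $\lambda=\mu|_{B_{r/2}(x)}$. For $y\in K\cap B_{r/2}(x)$ we have
$$\Gamma*\lambda(y)\le-A_{x,r}(y)\le-H_{x,r}(y')\le N(x,r).$$
Hence $\int\Gamma*\lambda\,d\lambda\le N(x,r)|\lambda|$.

On the other hand, $\lambda$ is carried by $\{|y''-x''|\le\delta r\}$, with $\delta=o(1)$. For $\delta\le s\le1$, its support can be partitioned into at most $Cs^{-m}$ sets of diameter at most $Csr$. By the Cauchy–Schwarz inequality,
$$(\lambda\otimes\lambda)(\{|y-\xi|\le Csr\})\ge cs^m|\lambda|^2 .$$
Since $d\ge2$, the layer-cake formula gives
$$\int\Gamma*\lambda\,d\lambda\ge cr^{2-n}|\lambda|^2\int_\delta^1s^{1-d}\,ds\ge cr^{2-n}|\lambda|^2\log\frac1\delta .$$
This proves (5.2).

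Put $G_{x,r}=H_{x,r/16}$. By (5.1), $|G_{x,r}|\le CN(x,r)$ on $\mathbb B'_{r/16}(x')$. Now apply (5.1) at scale $r/16$ and use (5.2). For each fixed $t\le\frac1{64}$ and all $y\in\Sigma\cap B_{r/64}(x)$, we obtain
$$N(y,tr)=\sup_{\mathbb B'_{tr}(y')}|G_{x,r}|+o(1)\,N(x,r).\tag{5.3}$$

### 5.2. A three-scale inequality

**Lemma 7.** *For each integer $l\ge0$ there are $\vartheta_l\in(0,\frac1{64})$ and $r_l>0$ such that, for $x\in\Sigma\cap B_{r_l}$ and $r\le r_l$, the sequence*
$$a_i=\vartheta_l^{-i(l+1/2)}N(x,\vartheta_l^ir),\qquad i\ge0,$$
*is convex.*

*Proof.* Write $\|G\|_s=\sup_{\mathbb B'_s(x')}|G_{x,r}|$. Expand $G_{x,r}$ in homogeneous polynomials about $x'$. Cauchy's estimates give, for $\vartheta<\frac1{64}$,
$$\|G\|_{\vartheta r}\le\sum_{j\le l}\vartheta^{-j}\|G\|_{\vartheta^2r}+\sum_{j>l}(16\vartheta)^j\|G\|_{r/16}.$$
By (5.3),
$$N(x,\vartheta r)\le2\vartheta^{-l}N(x,\vartheta^2r)+\big(C_l\vartheta^{l+1}+o(1)\big)N(x,r).$$
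Equivalently, $a_1\le2\vartheta^{1/2}a_2+(C_l\vartheta^{1/2}+o(1))a_0$. Choose first $\vartheta=\vartheta_l$ and then $r_l$ so that both coefficients are at most $\frac12$. Replacing $r$ by $\vartheta_l^ir$ gives $a_{i+1}\le\frac12(a_i+a_{i+2})$ for all $i$. ∎

A bounded convex sequence is nonincreasing. Hence, for $x\in\Sigma\cap B_{r_l}$,
$$N(x,s)=O(s^{l+1/2})\text{ as }s\to0\quad\Longrightarrow\quad N(x,\vartheta_l^ir)\le\vartheta_l^{i(l+1/2)}N(x,r)\quad(r\le r_l,\ i\ge0).\tag{5.4}$$
For $l=0,1$, the hypothesis of (5.4) holds at every $x\in\Sigma$ near $0$, since $N(x,s)\le s^2$ for small $s$.

We also note that
$$N(0,r)=O(r^{l+1/2})\text{ for every }l\quad\Longrightarrow\quad0\in\mathcal R_m.\tag{5.5}$$
Indeed, $|\mu[B'_r]|\le\mu(B_{8r})$, and by (2.1) we have $h\le N(0,r)+C\mu(B_{8r})^{2/n}$ on $B'_r$. So $0$ is flat, and Theorem 3 applies.

### 5.3. Proof of (b)

Let $x_j\in\mathcal R_m$ with $x_j\to0$. For large $j$, the tangent space $\{p_{x_j}=0\}$ of $K$ at $x_j$ is close to $\mathbb R^m\times\{0\}$. So near $x_j$ the set $K$ is a graph over $\mathbb R^m$, and $u$ is analytic with critical value identically zero. Thus $N(x_j,s)=0$ for small $s$.

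Fix $l$. By (5.4), $N(x_j,\vartheta_l^ir_l)\le C\vartheta_l^{i(l+1/2)}$ for all $i$ and all large $j$. By (5.1), $N(0,tr)\le C(l)N(x_j,r)$ whenever $|x_j|\le r/4$, $t\in[\vartheta_l/4,1/4]$ and $r$ is small. Taking $r=\vartheta_l^ir_l$ and $j$ large gives $N(0,s)=O(s^{l+1/2})$. By (5.5), $0\in\mathcal R_m$.

### 5.4. Proof of (a) and (c)

Let $0\in\mathcal X_m$. By (5.5) there is a least $l$ such that $N(0,r)$ is not $O(r^{l+1/2})$, and $l\ge2$. Put $s_i=\vartheta_l^ir_l$. By (5.1), the sequence $s_i^{-l-1/2}N(0,s_i)$ is unbounded. Being convex, it is eventually positive and increasing. So for large $i$ and all $q\ge1$,
$$N(0,\vartheta_l^qs_i)\ge\vartheta_l^{q(l+1/2)}N(0,s_i)>0.\tag{5.6}$$

The holomorphic functions
$$G^i(z')=\frac{G_{0,s_i}(s_iz')}{N(0,s_i)}$$
are uniformly bounded on $\mathbb B'_{1/16}$. Let $\mathcal G$ be the set of their locally uniform subsequential limits. It is compact. By (5.3), (5.6), and (5.4) with $l-1$, every $G\in\mathcal G$ satisfies
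$$\sup_{|z'|<\vartheta_l^q}|G|\ge\vartheta_l^{q(l+1/2)},\qquad\sup_{|z'|<\vartheta_{l-1}^q}|G|\le\vartheta_{l-1}^{q(l-1/2)}\qquad(q\ge1).$$
Thus every $G\in\mathcal G$ vanishes at $0$ to order exactly $l$.

Suppose that, along a subsequence, $G^i\to G$, $y_i\in\Sigma$ and $y_i/s_i\to y\in B_{1/64}$. We claim that
$$y''=0\quad\text{and}\quad G(y')=0.\tag{5.7}$$
The first statement follows from $u=p+o(|x|^2)$. For the second, apply (5.4) at $y_i$ with exponent $\frac12$, and then (5.1). This gives
$$N(y_i,\vartheta_0^qs_i/64)\le C\vartheta_0^{q/2}N(0,s_i).$$
By (5.3), $|G(y')|\le C\vartheta_0^{q/2}$ for every $q$, which proves (5.7).

Given $t_j\downarrow0$, choose $i(j)$ with $\vartheta_ls_{i(j)}<100t_j\le s_{i(j)}$. Pass to a subsequence along which $t_j/s_{i(j)}$ converges and $G^{i(j)}\to G$. By (5.7), the accumulation points of $t_j^{-1}\Sigma\cap B_1$ lie in a dilate of the real zero set of $G$. Since $G\not\equiv0$, this set has dimension at most $m-1$. The point $0\in\mathcal X_m$ was arbitrary, so (F3) proves (a).

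Now let $m=1$. The functions in $\mathcal G$ are uniformly bounded. By compactness, their $l$-th coefficients are bounded away from $0$. So there is $c_2\in(0,\frac1{100})$ such that no $G\in\mathcal G$ has a zero in $\{0<|z'|\le c_2\}$. If $y_j\in\Sigma\setminus\{0\}$ and $y_j\to0$, choose $i(j)$ with $\vartheta_lc_2<|y_j|/s_{i(j)}\le c_2$. Passing to a subsequence contradicts (5.7). This proves (c). ∎

## 6. The top stratum

### Proof of Theorem 1 for $m=n-1$

The statements are local, so we may use the set $\Sigma^\infty$ of (F2). Let $0\in\Sigma^\infty\cap\Sigma_{n-1}$, and write $P^k=P_{k,0}$. Let $\chi\ge0$ be a standard cutoff function, equal to $1$ on $B_r$ and supported in $B_{2r}$. Since $\mu=f-\Delta u$,
$$\mu(B_r)\le\int\chi\,(f-\Delta P^k)-\int(u-P^k)\Delta\chi=O(r^{n+k-1})\qquad\text{for every }k.$$
So $0$ is flat if and only if $h$ vanishes to infinite order at $0$. By (2.7), $h=H_{P^k}+O(|x'|^{k+1})$ for every $k$.

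*Proof of (a).* If $0\in\Sigma^\infty\cap\mathcal X_{n-1}$, then $0$ is not flat, by Theorem 3. Hence $h=Q+o(|x'|^l)$ for a nonzero homogeneous polynomial $Q$ of some degree $l$. Points $y\in K$ near $0$ satisfy $h(y')=0$ and $y''=o(|y|)$. So every accumulation point of $t^{-1}\Sigma\cap B_1$, as $t\to0$, lies in $\{Q=0\}\times\{0\}$. By (F3), $\dim(\Sigma^\infty\cap\mathcal X_{n-1})\le n-2$. Since $\dim(\Sigma\setminus\Sigma^\infty)\le n-2$, (a) follows.

*Proof of (b).* The set $\Sigma^\infty$ is closed, and its complement in the $(n-1)$-manifold $\mathcal R_{n-1}$ has dimension at most $n-2$. Hence $\Sigma^\infty$ contains $\mathcal R_{n-1}$ and its limit points.

Let $x_j\in\mathcal R_{n-1}$ with $x_j\to0\in\Sigma_{n-1}$. As in Section 5.3, for large $j$ the analytic germ $u(x_j+\cdot)$ has critical value identically zero. Its Taylor polynomial of degree $k$ is $P_{k,x_j}$. By (2.5), $H_{P_{k,x_j}}$ therefore has vanishing $k$-jet at $0$. Since $P_{k,x_j}\to P^k$, (2.5) also gives $H_{P_{k,x_j}}\to H_{P^k}$ uniformly on a complex neighbourhood of $0$. So $H_{P^k}$ has vanishing $k$-jet for every $k$. Thus $0$ is flat, and $0\in\mathcal R_{n-1}$ by Theorem 3. ∎

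### Proof of Corollary 2

The set
$$\Sigma\setminus\mathcal R_{n-1}=\mathcal X_{n-1}\cup\Sigma_0\cup\dots\cup\Sigma_{n-2}$$
is relatively closed in $\Omega$. By Theorem 1, its dimension is at most $n-2$. Every other free boundary point is regular or lies in $\mathcal R_{n-1}$. This proves the first statement.

Now assume that $K$ is compact and that $\mathbb R^n\setminus\Omega$ has no bounded component. By (F1), $\Sigma_{n-1}$ is closed. So $\mathcal R_{n-1}$ is compact, by Theorem 1(b). Suppose it is nonempty, and let $S$ be a connected component. Then $S$ is a compact hypersurface without boundary. By the Jordan–Brouwer theorem, it bounds a bounded domain $D$, and the assumption on $\Omega$ gives $D\subset\Omega$.

The function $u\ge0$ is subharmonic and vanishes on $S$, so $u=0$ in $D$. This contradicts the fact that $K$ coincides with $S$ near $S$. Hence $\mathcal R_{n-1}=\emptyset$ and $\dim\Sigma\le n-2$. ∎
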